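\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathbb L}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{On the length of loops in critical planar\\ percolation and random-cluster models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the probability that the interface through a given edge of a critical planar model has exactly $n$ steps. For site percolation on the triangular lattice, and for the random-cluster model on $\Z^2$ with $1\le q<4$, it is comparable to $1/n$ times the probability of having at least $n$ steps, for every large $n$ that parity allows. On the triangular lattice it is thus of order $n^{-8/7}$, which establishes the value $15/7$ predicted for the size exponent of percolation hulls. For the FK-Ising model we find $n^{-6/5+o(1)}$. The proof extracts from the length, at every scale, a long sum of independent Bernoulli variables.
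\end{abstract}

\noindent\textbf{Keywords}: percolation hulls, random-cluster model, local limit estimates, Bernoulli decomposition, Lorentz lattice gas.

\medskip

\noindent\textbf{2020 MSC}: 60K35, 82B43, 82B27.

\section{Introduction}

This paper concerns the probability that an interface of a critical planar model closes after exactly $n$ steps. We work with site percolation on the triangular lattice and with the random-cluster model on $\Z^2$ of any cluster weight $1\le q<4$. If $L$ is the length of the loop through a given edge, we prove that
\begin{equation}\label{intro}
\P(L=n)\asymp \frac1n\,\P(L\ge n)
\end{equation}
for all large $n$ allowed by parity. On the triangular lattice this gives $\P(L=n)\asymp n^{-8/7}$, so the number of hulls of length $n$ per unit area is of order $n^{-15/7}$. The precise statement is Theorem \ref{main}, and the estimate behind it is Theorem \ref{key}.

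The explicit exponents are collected in Section \ref{appl}, which can be read right after Theorem \ref{main}. Besides (\ref{intro}), we show that consecutive point probabilities have ratio $1+O(1/n)$, and we determine the spatial size of a loop conditioned on its exact length.

The value $15/7$ goes back to Ziff \cite{Z}. He obtained it from a scaling hypothesis and the hull dimension $7/4$, which Saleur and Duplantier \cite{SD} then derived by Coulomb gas methods. The same exponent describes closed orbits of Lorentz lattice gases \cite{ZKC,CC} and ring polymers at the $\Theta$ point \cite{CJMS,DS}. The rigorous results in the literature concern cumulative quantities. The two-arm exponent of Smirnov and Werner \cite{SW}, in the sharp form of Du, Gao, Li and Zhuang \cite{DGLZ}, gives the order of $\P(L\ge n)$ on the triangular lattice. Garban, Pete and Schramm \cite{GPS} and Holden, Li and Sun \cite{HLS} prove that the rescaled length of the exploration path converges in law. Such statements do not determine the probability of a single value of $n$. Our proof of (\ref{intro}) uses neither exact exponents nor a scaling limit, and it does not need independence.

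Several of its ingredients have a history. Isolating a Bernoulli part in order to prove a local limit theorem is the method of McDonald \cite{McD}. Penrose and Peres \cite{PP} find independent summands in shielded boxes of a spatial model, and Bollob\'as, Fill and Riordan \cite{BFR} smooth in several rounds in their study of Quicksort. Proposition \ref{pattern} is a mesoscopic analogue of Kesten's pattern theorem \cite{K63}. Here the fluctuations of $L$ are as large as $L$ itself, so the summands have to be produced at all scales up to the diameter of the loop.

The plan is the following. Section \ref{frame} describes the models and states the results. In Sections \ref{upper} and \ref{lower} we deduce the upper and the lower bound from Theorem \ref{key}. That theorem is proved in Section \ref{proof}. Section \ref{appl} contains the applications.

\section{Main results}

\subsection{The framework}\label{frame}

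Constants $c,C>0$ may change from line to line and, unless we say otherwise, depend only on the model. We write $a\asymp b$ if $cb\le a\le Cb$, and $B(z,r)$ for the Euclidean disc.

\medskip

$\square$ \textbf{Model (T).} The \emph{sites} are the vertices of the triangular lattice $\LL=\Z+e^{i\pi/3}\Z$. They are open or closed independently with probability $1/2$. An open (closed) path is a lattice path through open (closed) sites. The \emph{steps} are the edges of the dual hexagonal lattice, and $e^*$ is the edge of $\LL$ that crosses the step $e$. The steps for which $e^*$ has one open and one closed end form the loops. We set $d=2$.

\medskip

$\square$ \textbf{Model (FK).} Here $\LL=\Z^2$ and $\P$ is the infinite-volume random-cluster measure with $1\le q<4$ and $p=\sqrt q/(1+\sqrt q)$. The sites are the edges, located at their midpoints. An open path uses open edges, and a closed path is a dual path that crosses only closed edges. The steps are the edges of the medial lattice. The segment $e^*$ crosses $e$ and joins a vertex, its open end, to a dual vertex, its closed end. Every step lies on a loop of the usual loop representation, drawn with rounded corners. We set $d=4$.

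\medskip

$\square$ \textbf{Loops.} In both models the loops are almost surely finite. They are disjoint simple curves which avoid all open and closed paths, and their lengths belong to $d\Z$. We orient them so that the open side is on the left. An \emph{arc} is a connected piece of a loop. In (FK), opening an edge multiplies the weight by $\sqrt q$ if this splits a loop and by $1/\sqrt q$ if it merges two loops. So, given the sites outside a finite set,
\begin{equation}\label{weight}
\text{the conditional weight is proportional to }\sqrt q^{\,\#\{\text{loops touching the set}\}}.
\end{equation}
This also holds in (T), with $q=1$.

We fix a step $e_0$ next to the origin and call $\gamma$ the loop through it. Its number of steps is $L$ and its largest distance from the origin is $\mathrm{rad}(\gamma)$. Both are $0$ if there is no such loop.

\medskip

$\square$ \textbf{Arms and rungs.} A step $e$ \emph{has two arms to distance $R$} if one end of $e^*$ is joined to distance $R$ by an open path and the other by a closed path. Let $\alpha(R)$ be the probability of this event, and put
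\[
\ell(R)=R^2\alpha(R).
\]
A step $e$ with midpoint in $B(z,s/4)$ is a \emph{rung at $(z,s)$} if one end of $e^*$ is joined by an open path in $z+[-s,s]\times[-s/2,3s]$ to the top of this rectangle, and the other by a closed path in $z+[-s,s]\times[-3s,s/2]$ to its bottom. We denote by $M_s(z)$ the number of rungs at $(z,s)$. For large $s$ it depends only on the sites in $B(z,3.5s)$. It is increasing in the sites at height more than $s/2+1$ above $z$, and decreasing in those more than $s/2+1$ below $z$.

\medskip

$\square$ \textbf{Known estimates.} We use the following facts, at scales larger than a constant. For (T) see \cite{K87,N}. For (FK), see \cite{G} for (P1), \cite{DST,DMT} for (P2) and (P3), and \cite{DMT} for (P4) and (P5).

\begin{itemize}
\item[(P1)] Given the sites outside a finite set, the sites inside are positively associated. In (FK) they follow a random-cluster measure, which increases with the boundary condition.

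\item[(P2)] Let $Q$ be a rectangle of bounded aspect ratio with shorter side $r$, and let $Q'$ be its $r/4$-neighbourhood. Whatever the sites outside $Q'$, a crossing of $Q$ of prescribed type (open or closed) and direction has conditional probability at least $c$. The number of disjoint arcs that join two opposite sides of $Q$ has bounded mean.

\item[(P3)] If $E$ depends on the sites in $B(z,r)$ and $F$ on those outside $B(z,2r)$, then $\P(E\cap F)\asymp\P(E)\P(F)$.

\item[(P4)] For $1\le r\le R$, the probability that an open and a closed path cross $B(z,R)\setminus B(z,r)$ is comparable to $\alpha(R)/\alpha(r)$. It lies between $c\,r/R$ and $C(r/R)^{\eta}$, for some $\eta>0$.

\item[(P5)] (Separation of arms.) A step with midpoint in $B(z,s/4)$ is a rung at $(z,s)$ with probability at least $c\,\alpha(s)$.
\end{itemize}

From (P4) and the monotonicity of $\alpha$,
\begin{equation}\label{growth}
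c\,\frac Rr\le\frac{\ell(R)}{\ell(r)}\le\Big(\frac Rr\Big)^2,\qquad 1\le r\le R.
\end{equation}
If an event $F$ is increasing in the sites of $Q'$, we condition on the other sites and use (P1) and (P2) to get
\begin{equation}\label{insert}
\P(F\cap\{Q\text{ has an open crossing in a given direction}\})\ge c\,\P(F).
\end{equation}
The same is true for closed crossings if $F$ is decreasing in $Q'$. When we use (\ref{insert}), we say that we \emph{insert} a crossing.

Let $N=N(n)$ be the smallest power of two with $\ell(N)\ge n$, so that $\ell(N)\asymp n$. Our main result reads as follows.

\begin{theorem}\label{main}
In the models (T) and (FK), the following holds for all large $n\in d\Z$.

\smallskip
\textbf{A.} One has
\[
\P(L=n)\asymp\frac1{N^2}\asymp\frac{\alpha(N)}n\asymp\frac{\P(L\ge n)}n .
\]

\textbf{B.} One has $\P(L=n+d)=(1+O(1/n))\,\P(L=n)$.

\smallskip
\textbf{C.} For every $t\ge1$, $\ \P\big(\mathrm{rad}(\gamma)\notin[N/t,\,tN]\ \big|\ L=n\big)\le C/t$.
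\end{theorem}

\begin{remark}
We do not prove that $n\P(L=n)/\P(L\ge n)$ converges. The value $q=4$ is left out because the arm estimates of \cite{DMT} assume $q<4$.
\end{remark}

To prove the theorem we localize on the events
\[
A_R=\{R\le\mathrm{rad}(\gamma)<2R\},\qquad R\ge1,
\]
which satisfy $\P(A_R)\le C\alpha(R)$. The geometric work is contained in the next statement, whose proof occupies Section \ref{proof}.

\begin{theorem}\label{key}
There are constants $\Lambda,s_0,k_0,C_0\ge1$ with the following properties.

\smallskip
\textbf{A.} Let $R\ge1$ and $s\ge s_0$. On an enlarged probability space there is a $\sigma$-field $\mathcal G$ containing $A_R$ such that, on $A_R$,
\[
L=L_0+\sum_{i=1}^K a_i\varepsilon_i,\qquad \ell(s)\le a_i\le\Lambda\ell(s).
\]
Here $L_0$, $K$ and the $a_i$ are $\mathcal G$-measurable, and given $\mathcal G$ the $\varepsilon_i$ are independent and uniform on $\{0,1\}$. Moreover
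\begin{equation}\label{manyK}
\P(A_R,\ K<cR/s)\le C\alpha(R)e^{-cR/s}.
\end{equation}
For $s=s_0$ there is also such a representation with all $a_i$ equal to $d$.

\smallskip
\textbf{B.} Let $k\ge k_0$ be an integer and let $n$ be large enough, depending on $k$. There are $s\ge s_0$ and $R$ with $\ell(s)\asymp n/k$ and $ks\le R\le Cks$ such that
\[
\P\big(A_R,\ |L-n|\le\Lambda\ell(s)\big)\ge e^{-C_0k}\alpha(R).
\]
\end{theorem}

\subsection{Regularity and the upper bound}\label{upper}

We begin with a moment bound of a classical type, see \cite{Ng}.

\begin{lemma}\label{moments}
Let $Y$ be the number of steps in a disc of radius $20R$ which have two arms to distance $R$. For every integer $k\ge1$,
\[
\E(Y^k)\le C_k\,\ell(R)^k\qquad\text{and}\qquad \E(L^k1_{A_R})\le C_k\,\alpha(R)\ell(R)^k .
\]
\end{lemma}

\textbf{Proof.} Take $k+1$ steps in the disc and let $d_1,\dots,d_k$ be the edge lengths of their minimal spanning tree, rounded up to at least $1$. We claim that they all have two arms with probability at most $C_k\alpha(R)\prod_i\alpha(d_i)$.

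Merge the steps into groups by adding the tree edges in increasing order. Consider a group formed at length $a$ and merged again at length $b$, where $a=1$ for a single step and $b=R$ for the last group. Its diameter is at most $ka$. If $b>2500ka$, two arms cross the annulus of radii $50ka$ and $b/50$ around one of its points. These annuli are nested or separated with enough room to apply (P3), starting from the smallest. By (P4) each group contributes a factor $C_k\alpha(b)/\alpha(a)$, and this factor is at least $1$ for the groups without an annulus. Every merger ends two groups and starts one, so the product telescopes to the claimed bound.

By (P4), the sum of $\alpha(|e|\vee1)$ over the steps with $|e|\le40R$ is at most $C\ell(R)$. Summing over the trees and over the positions of the steps gives the first estimate. For the second one we keep one step equal to $e_0$, and we note that for large $R$ every step of $\gamma$ has two arms to distance $R/4$ on $A_R$. $\square$

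\medskip

For $n\in d\Z$ put $f_R(n)=\P(A_R,\,L=n)$ and $\Delta f(n)=f(n+d)-f(n)$.

\begin{proposition}\label{regular}
For $j=0,1,2$,
\begin{equation}\label{smooth}
|\Delta^jf_R(n)|\le C\alpha(R)\ell(R)^{-j-1}.
\end{equation}
For $j=0,1$ and $n>0$,
\begin{equation}\label{local}
|\Delta^jf_R(n)|\le C\,\frac{\alpha(N)}{n^{j+1}}\,\min\Big(\frac RN,\frac NR\Big).
\end{equation}
\end{proposition}

\textbf{Proof.} We first show that
\begin{equation}\label{fourier}
\big|\E(e^{itL}1_{A_R})\big|\le C\alpha(R)\exp\big(-c\sqrt{|t|\ell(R)}\big),\qquad |t|\le\pi/d .
\end{equation}
By Theorem \ref{key} A, the left side is at most $\E\big(1_{A_R}\prod_{i\le K}|\cos(ta_i/2)|\big)$.

Suppose that $0<\Lambda\ell(s_0)|t|\le1$. Let $s$ be the largest number of the form $2^is_0$ with $\Lambda\ell(s)|t|\le1$. Then $1/(4\Lambda)\le|t|a_i\le1$, so each cosine is at most $1-c$, and (\ref{manyK}) gives the bound $C\alpha(R)e^{-cR/s}$. If $s\le R$, then $R/s\ge\sqrt{|t|\ell(R)}$ by (\ref{growth}). If $s>R$, then $|t|\ell(R)\le C$ and (\ref{fourier}) is trivial. For larger $|t|$ we use the representation with $a_i=d$, which gives $C\alpha(R)e^{-cR}$. This proves (\ref{fourier}), and Fourier inversion gives (\ref{smooth}).

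For $R\ge N$, (\ref{local}) follows from (\ref{smooth}) and (\ref{growth}). Let $R<N$ and put $\theta=\ell(R)/n\le CR/N$. For every integer $h\ge1$,
\[
f_R(n)\le\frac{\P(A_R,\,L\ge n)}h+(h-1)\sup|\Delta f_R| .
\]
Lemma \ref{moments} bounds the numerator by $C\alpha(R)\theta^{16}$. We take $h=\lceil\ell(R)\theta^8\rceil$ and find $f_R(n)\le C\alpha(R)\theta^8/\ell(R)$. The same bound holds at all larger arguments. Next,
\[
|\Delta f_R(n)|\le\frac{|f_R(n+hd)-f_R(n)|}h+(h-1)\sup|\Delta^2f_R| ,
\]
and $h=\lceil\ell(R)\theta^4\rceil$ gives $|\Delta f_R(n)|\le C\alpha(R)\theta^4/\ell(R)^2$. So for $j=0,1$ we have $|\Delta^jf_R(n)|\le C\alpha(R)\theta^2n^{-j-1}$. Since $\alpha(R)\le C\alpha(N)N/R$, we obtain (\ref{local}). $\square$

\subsection{The lower bound}\label{lower}

Theorem \ref{key} B puts some mass in a window around $n$. We will show that, as the window shrinks by a factor $\theta$, this mass decreases no faster than $\theta^{3/2}$. If $f_R(n)$ were negligible, (\ref{smooth}) would make it decrease like $\theta^2$. The tool is the following elementary inequality.

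\begin{lemma}\label{coins}
Let $S=x+\sum_{i=1}^Ka_i\varepsilon_i$, where $b/\Lambda\le a_i\le b$ and the $\varepsilon_i$ are independent and uniform on $\{0,1\}$. Let $D\ge1$, $H=\lceil\Lambda D\rceil$, $0<u\le1/8$ and $K\ge H/u$. Then
\[
\P(|S|\le Db)\le3He^{9uH}\,\P(|S|\le b)+2e^{-2u^2K}.
\]
\end{lemma}

\textbf{Proof.} Let $V=\sum_i\varepsilon_i$. By Hoeffding's inequality, $|V-K/2|\le uK$ except with probability $2e^{-2u^2K}$. Fix $v$ in this range. Given $V=v$, turn ones into zeros one at a time, in a uniformly random order. After $j$ changes the configuration is uniform on $\{V=v-j\}$. Each change lowers $S$ by an amount in $[b/\Lambda,b]$. So if $b<S\le Db$ at the start, then $|S|\le b$ after some number $j\le H$ of changes. Moreover
\[
\frac{\P(V=v)}{\P(V=v-j)}\le\Big(\frac{1+4u}{1-4u}\Big)^H\le e^{9uH}.
\]
Summing over $v$ and $j$ gives $He^{9uH}\P(|S|\le b)$ for the contribution of $\{b<S\le Db\}$. Negative values are treated in the same way. $\square$

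\medskip

\textbf{Proof of Theorem \ref{main}.} Summing (\ref{local}) over the powers of two, we get for large $n$
\begin{equation}\label{up}
\P(L=n)\le C\frac{\alpha(N)}n,\qquad|\P(L=n+d)-\P(L=n)|\le C\frac{\alpha(N)}{n^2}.
\end{equation}

We turn to the lower bound. Let $k$ be a large constant, to be chosen below, and take $s,R$ from Theorem \ref{key} B. Put $m(h)=\P(A_R,\,|L-n|\le h)/\alpha(R)$. We apply Theorem \ref{key} A at a scale $r\ge s_0$, and Lemma \ref{coins} conditionally on $\mathcal G$. With $b=\Lambda\ell(r)$ this gives
\begin{equation}\label{shrink}
m(Db)\le3He^{9uH}m(b)+Ce^{-c_1u^2R/r}\qquad\text{if }c_1R/r\ge H/u,
\end{equation}
for a constant $c_1>0$.

By (\ref{growth}) we can fix $\sigma\ge2$ such that $\ell(\sigma r)/\ell(r)\ge(40\Lambda)^2$ for all $r\ge1$. Put $u_0=1/(16\Lambda\sigma^2)$ and fix $\sigma_0\ge1$ with $c_1u_0^2\sigma_0\ge2C_0$. Define
\[
r_j=\frac s{\sigma_0\sigma^j},\qquad b_j=\Lambda\ell(r_j),\qquad D_j=\frac{b_j}{b_{j+1}}\in[(40\Lambda)^2,\sigma^2].
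\]
Then $R/r_j\ge k\sigma_0\sigma^j$. For large $k$, the condition in (\ref{shrink}) therefore holds in all the applications that follow.

First we use (\ref{shrink}) with $r=r_0$, $D=\sigma_0^2$ and $u=1/8$. Since $Db_0\ge\Lambda\ell(s)$, the left side is at least $e^{-C_0k}$, while the error term is at most $Ce^{-2C_0k}$. So for large $k$
\[
m(b_0)\ge m_0:=c\,e^{-C_0k},
\]
with $c$ independent of $k$. Next we use (\ref{shrink}) with $r=r_{j+1}$, $D=D_j$ and $u=u_0$. Now $3He^{9uH}\le20\Lambda D_j\le\frac12D_j^{3/2}$, and so
\[
m(b_j)\le\tfrac12D_j^{3/2}\,m(b_{j+1})+Ce^{-2C_0k\sigma^j}.
\]
We fix $k$ so large that the last term is at most $\frac12m_0\sigma^{-3j}$ for every $j\ge0$. Put $\theta_j=b_j/b_0\in[\sigma^{-2j},2^{-j}]$. By induction, $m(b_j)\ge m_0\theta_j^{3/2}$ as long as $r_j\ge s_0$.

On the other hand, (\ref{smooth}) and $\ell(R)\ge cb_0$ give
\[
m(b_j)\le C\theta_j\Big(\frac{b_0f_R(n)}{\alpha(R)}+\theta_j\Big).
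\]
We fix $j$ such that $C2^{-j/2}\le m_0/2$. For large $n$ we have $r_j\ge s_0$, and the two bounds yield $f_R(n)\ge c\,\alpha(R)/b_0$. As $k$ is fixed, $b_0\asymp\ell(R)\asymp n$ and $R\asymp N$. Thus $\P(L=n)\ge c\,\alpha(N)/n$.

Together with (\ref{up}) and (\ref{local}), this proves B, C and $\P(L=n)\asymp\alpha(N)/n\asymp N^{-2}$. Finally, the lengths in $[2^in,2^{i+1}n)$ have total probability comparable to $\alpha(N(2^in))$. By (\ref{growth}) and (P4) this is at most $C2^{-\eta i/2}\alpha(N)$. Hence $\P(L\ge n)\asymp\alpha(N)$. $\square$

\section{Proof of Theorem \ref{key}}\label{proof}

We will find regions which a loop enters and leaves exactly once. Resampling the middle of such a region changes the length of the loop but not its route elsewhere. We must show that the change can be of order $\ell(s)$ in a region of size $s$, and that every long arc passes through many of these regions.

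\subsection{Boxes with many rungs}

\begin{lemma}\label{rungs}
For every $\lambda>0$ there is $c(\lambda)>0$ such that $\P(M_s(z)\ge\lambda\ell(s))\ge c(\lambda)$ for all $z$ and all large $s$.
\end{lemma}

\textbf{Proof.} By (P5) and Lemma \ref{moments}, $\E M_s(z)\ge c\,\ell(s)$ and $\E M_s(z)^2\le C\ell(s)^2$. The Paley--Zygmund inequality proves the claim for some small value $\lambda_*$.

Now fix an integer $m$ and put $r=s/(1000m)$. Place an $m\times m$ square array of points $z'$, with spacing $20r$, in $B(z,s/8)$. By (P3), the events $M_r(z')\ge\lambda_*\ell(r)$ all occur with probability at least $c^{m^2}$. We then insert two interlocking combs.
\begin{itemize}
\item Along each row we insert an open crossing at heights $[r,2r]$ above the row, and a closed crossing at the same distance below it.
\item We prolong the open crossings to the left until they meet a vertical open crossing, placed to the left of the array, which rises to height $3s$ above $z$.
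\item We prolong the closed crossings to the right until they meet a vertical closed crossing, placed to the right of the array, which descends to $3s$ below $z$.
\end{itemize}
All rectangles have width $r$, and those of opposite types stay at distance at least $r$ from each other. In view of the monotonicity of $M_r(z')$, (\ref{insert}) applies each time, and the total cost depends only on $m$.

Every rung at some $(z',r)$ is now a rung at $(z,s)$. Therefore, by (P4),
\[
M_s(z)\ge m^2\lambda_*\ell(r)\ge c\,\ell(s)\frac{\alpha(r)}{\alpha(s)}\ge c\,m^\eta\ell(s),
\]
and it suffices to take $m$ large. $\square$

\subsection{Stations}\label{stations}

Let $z\in\LL$, let $s$ be large, and use coordinates centred at $z$. We denote by $W(a)$ the event that $[-a,a]\times[s,2s]$ has an open horizontal crossing and $[-a,a]\times[-2s,-s]$ a closed one. We call these crossings the \emph{walls}. The point $z$ is a \emph{station} if $W(10s)$ holds and there is a rung at each of $((-8s,0),s)$ and $((8s,0),s)$. Let $I_z$ be the set of sites in $B(z,s/2)$. Being a station depends only on the sites of $B(z,11s)$ outside $I_z$.

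At a station we choose, by a fixed rule using these sites only, a left and a right rung, their arms, and two walls. The open arms and the upper wall contain a simple path between the open ends of the two rungs. The closed ends are joined in the same way. With the two segments $e^*$, these paths form a Jordan curve $J\subset B(z,11s)$ which surrounds $B(z,s)$. The loops cross $J$ at the two rungs and nowhere else. So inside $J$ there is exactly one arc, which joins the rungs, together with some complete loops. Let $X$ be the number of steps of this arc. We record three properties.

\begin{itemize}
\item[(S1)] Changing the sites of $I_z$ changes only this arc and the complete loops inside $J$. By (\ref{weight}), the conditional law $\nu$ of $X$ given the sites outside $I_z$ depends only on the sites in $B(z,11s)$. For stations with disjoint discs $B(z,11s)$ the weight (\ref{weight}) factorizes, so their variables $X$ are independent given the sites outside $\bigcup_zI_z$.

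\item[(S2)] One has $X\ge M_s(z)$. Indeed, the arc crosses the strip $|x|\le s$ within $|y|\le2s$. It must meet the curve formed by a rung at $(z,s)$ and its arms, and it can do so only at the rung.

\item[(S3)] If $\nu$ is not a point mass, the arc meets $B(z,s)$, since otherwise it would not depend on $I_z$. In that case a loop with a point outside $B(z,11s)$ contains the arc if and only if it meets $B(z,s)$.
\end{itemize}

Given $\lambda,\Lambda\ge1$ and $0<\kappa\le1/2$, we call a station \emph{good} if
\[
\nu\big([0,\lambda\ell(s)]\big)\ge\tfrac12\qquad\text{and}\qquad\nu\big([3\lambda\ell(s),\Lambda\ell(s)]\big)\ge\kappa .
\]
Let $\nu^-$ and $\nu^+$ be $\nu$ conditioned on the first and on the second interval. We put
\[
S_z=\{z\text{ is a good station}\}\cap W(15s).
\]
This event depends only on the sites of $B(z,16s)$ outside $I_z$. Outside $B(z,11s)$ it is increasing above the horizontal axis and decreasing below it. So its walls can be prolonged by inserting crossings.

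\begin{lemma}\label{good}
There are $c_0>0$ and $\lambda_0\ge1$ with the following property. For every $\lambda\ge\lambda_0$ one can choose $\Lambda$, $\kappa$ and $s_0$ such that $\P(S_z)\ge c_0$ for all $s\ge s_0$.
\end{lemma}

It will matter that $c_0$ does not depend on $\lambda$.

\medskip

\textbf{Proof.} In this proof $c_2$, $c_3$ and $C$ do not depend on $\lambda$. Put $r=s/100$ and $E=\{M_r(z)\ge3\lambda\ell(s)\}$. By Lemma \ref{rungs} and (\ref{growth}), $\P(E)\ge c'(\lambda)>0$ for large $s$. Let $F$ be the event that $z$ is a station and $W(15s)$ holds. Let $E'$ be the event that $[-2r,2r]\times[r,2r]$ has an open horizontal crossing, that $[-r/2,r/2]\times[r,3s]$ has an open vertical crossing, and that their mirror images in the horizontal axis have the corresponding closed crossings. On $E'$ every rung at $(z,r)$ is a rung at $(z,s)$. So (S2) gives $X\ge3\lambda\ell(s)$ on $E\cap E'\cap F$.

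Starting from $E$, we add the rungs at $(\pm8s,0)$ by (P3) and Lemma \ref{rungs}. Then we insert the two walls and the four crossings of $E'$. This gives $\P(E\cap E'\cap F)\ge c_2\P(E)$. Let $\mathcal O$ be generated by the sites outside $I_z$. Then $F\in\mathcal O$, and the variable
\[
U=1_F\,\frac{\P(E\cap E'\mid\mathcal O)}{\P(E)}
\]
has mean at least $c_2$. Since $E$ depends only on $B(z,s/4)$, (P3) gives $U\le C$. Hence $U\ge c_2/2$ with probability at least some $c_3>0$. On this event
\[
\nu\big([3\lambda\ell(s),\infty)\big)\ge2\kappa,\qquad\text{where }\kappa=c_2c'(\lambda)/4 .
\]
Every step counted by $X$ has two arms to distance $s$, so $\E(X1_F)\le C\ell(s)$. We apply Markov's inequality twice. If $\lambda\ge\lambda_0$, then $\nu((\lambda\ell(s),\infty))\le1/2$ on $F$, except with probability $c_3/4$. If $\Lambda$ is large in terms of $\kappa$, then $\nu((\Lambda\ell(s),\infty))\le\kappa$ on $F$, except with probability $c_3/4$. We take $c_0=c_3/2$. $\square$

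\medskip

The value of $\lambda$ will be fixed in Section \ref{partB}, and this fixes $\Lambda$, $\kappa$ and $s_0$.

At scale $s_0$ we call a station \emph{fine} if $\nu$ has two atoms at distance exactly $d$. Only finitely many laws $\nu$ occur at this scale, so these atoms have mass at least $c$. Suppose that in $B(z,16s_0)$ the open sites are exactly those with $y\ge0$. Then $z$ is a station and $W(15s_0)$ holds. Opening one site of $I_z$ just below the axis increases $X$ by $2$ in (T) and by $4$ in (FK), so the station is fine. Every finite pattern has positive probability. Hence the analogue of $S_z$ with ``fine'' in place of ``good'' has positive probability, and it has the same monotonicity.

\subsection{Long arcs meet many stations}

Put $g=\lceil100s\rceil$.

\begin{proposition}\label{pattern}
Let $s_0\le s\le10^{-5}R$ and $Q=[R/8,R/2]\times[-R,R]$. Except with probability $Ce^{-cR/s}$, every oriented arc that runs in $Q$ from the left side to the right side meets $B(z,s)$ for at least $cR/s$ good stations $z\in g\LL$ of abscissa at least $R/4$. For $s=s_0$ the same holds with fine stations.
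\end{proposition}

\textbf{Proof.} Let $\Pi=\{x>R/8\}$. For a step $e$ which enters $Q$ through its left side, let $\gamma_e$ be the arc that starts with $e$ and is stopped on leaving $Q$. Consider the vertical lines of abscissa $x_j=R/4+20gj$, for $0\le j\le R/(100g)$. Let $\mathcal F_j$ record the sites that determine $\gamma_e$ up to its first step with midpoint of abscissa at least $x_j$, and also all sites of $B(0,2R)$ with abscissa at most $x_j-8g$.

Suppose that this step exists. Call $w=(w_1,w_2)$ its midpoint and $\omega$ the arc up to $w$, so that $\omega$ lies in $\{x\le w_1\}$. Choose $z=(z_1,z_2)\in g\LL$ with $8g\le z_1-w_1\le9g$ and $|z_2-w_2|\le g$. We claim that, given $\mathcal F_j$, the following has probability at least $c$:
\begin{itemize}
\item[$(*)$] $S_z$ holds and, within $\Pi\cap\{x<x_{j+1}\}$, an open path joins its upper wall to the left side of $\omega$ and a closed path joins its lower wall to the right side of $\omega$.
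\end{itemize}

No site of $B(z,32s)$ has been revealed. So $S_z$ has conditional probability at least $c$, by (P3) and Lemma \ref{good}. We prolong both walls to the abscissa $w_1+g$ by inserting a bounded number of crossings.

Let $\rho$ be the broken line that goes from $w$ to $(w_1+g,z_2)$ and then horizontally to the right. The curve $\omega\cup\rho$ cuts $\Pi$ into an upper part $\Pi^+$, which borders the left side of $\omega$, and a lower part $\Pi^-$. Let $\mathcal C$ be the set of sites in $B(w,7g)\setminus B(w,2g)$ at distance at least $s/2$ from $\rho$. Let $\mathcal C^\pm$ consist of its unrevealed sites in $\Pi^\pm$.

Consider the auxiliary measure on $\mathcal C$ for which all other sites are closed. By (P1) and (P2), with probability at least $c$ it contains an open path which crosses the strip of the upper wall vertically and then turns counterclockwise around $w$ until it arrives just below $\rho$. By (P1) this remains true if we condition all sites of $\mathcal C\setminus\mathcal C^+$ to be open. Such a path goes from $\Pi^+$ to $\Pi^-$. So it has an initial part, made of sites of $\mathcal C^+$, which reaches the left side of $\omega$.

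Now condition the true model on all sites outside $\mathcal C^+$. The resulting law on $\mathcal C^+$ dominates the conditioned auxiliary law. In (T) the two laws are equal. In (FK), a vertex common to an edge of $\mathcal C^+$ and an edge of $\mathcal C\setminus\mathcal C^+$ lies on the left side of $\omega$. All such vertices are joined by revealed open edges, so the true boundary condition is the larger one. The event built so far is increasing in $\mathcal C^+$. By (P1) we can thus add the open connection to $\omega$ at a bounded cost. The dual argument in $\mathcal C^-$ adds the closed connection, and the claim is proved.

On $(*)$, the two connections, the walls and the left rung of the station with its arms contain a crosscut of $\Pi\setminus\omega$ from the left side of $\omega$ to its right side. This crosscut encloses the tip $w$ in a bounded region contained in $\{x<x_{j+1}\}$. The loop has to leave the region in order to close, and it can do so only through the rung. It therefore traverses the arc of the station, and by (S3) it meets $B(z,s)$ before it reaches the abscissa $x_{j+1}$.

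Call trial $j$ a success if $\gamma_e$ is stopped before $x_{j+1}$, or if $z$ is a good station and $\gamma_e$ meets $B(z,s)$ before $x_{j+1}$. Success is $\mathcal F_{j+1}$-measurable and has probability at least $c$ given $\mathcal F_j$. Different trials use different points $z$. So, given $\mathcal F_0$, the probability that $\gamma_e$ crosses $Q$ with fewer than $cR/s$ successes is at most $Ce^{-cR/s}$. By (P2), the mean number of $e$ for which $\gamma_e$ reaches the abscissa $R/4$ is bounded. Summing over $e$ gives the result. The proof for fine stations is the same. $\square$

\subsection{Proof of part A}

If $s>10^{-5}R$ we take $K=0$, and (\ref{manyK}) is trivial. Otherwise let $\mathcal S$ be the set of $z\in g\LL$ with $R/4\le|z|\le3R/4$ which are good stations after some rotation of the lattice about $z$. For each of them we use the first such rotation, in a fixed order. Let $\mathcal G_0$ be generated by $\mathcal S$ and the sites outside $\bigcup_{z\in\mathcal S}I_z$.

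The discs $B(z,11s)$ are disjoint, lie in $B(0,R)$ and avoid $e_0$. The set $\mathcal S$ does not depend on any of the sets $I_z$. So by (S1) and (S3), the event $A_R$ and the set $\mathcal S_\gamma$ of those $z\in\mathcal S$ for which $\gamma$ meets $B(z,s)$ are $\mathcal G_0$-measurable. Moreover
\[
L=L_0'+\sum_{z\in\mathcal S_\gamma}X_z,
\]
where $L_0'$ is $\mathcal G_0$-measurable and, given $\mathcal G_0$, the $X_z$ are independent with laws $\nu_z$.

We estimate the size of $\mathcal S_\gamma$. Consider the hexagon or square defined by $\langle x,v\rangle\le R/2$ for all unit vectors $v\in\LL$. It lies in $B(0,0.71R)$. On $A_R$, follow $\gamma$ from $e_0$ until it first leaves this polygon. Up to a lattice rotation, a final part of this path crosses the rectangle $Q$ of Proposition \ref{pattern} from left to right. The exceptional events of that proposition, for the various rotations, depend only on sites outside $B(0,R/10)$. On $A_R$ the step $e_0$ has two arms to distance $R/30$. So (P3) and (P4) give
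\[
\P(A_R,\ |\mathcal S_\gamma|<cR/s)\le C\alpha(R)e^{-cR/s}.
\]

Since $\nu_z\ge\kappa(\nu_z^-+\nu_z^+)$, we can generate $X_z$ as follows. With probability $2\kappa$ we declare $z$ active, draw $x_z^\pm$ from $\nu_z^\pm$, and set $X_z=x_z^-+(x_z^+-x_z^-)\varepsilon_z$ with a fair coin $\varepsilon_z$. Otherwise we draw $X_z$ from the remaining part of $\nu_z$. Let $\mathcal G$ be generated by $\mathcal G_0$ and all these choices except the coins, and let $K$ be the number of active points of $\mathcal S_\gamma$. The differences $x_z^+-x_z^-$ lie in $[\ell(s),\Lambda\ell(s)]$. Given $\mathcal G_0$, $K$ is binomial with parameters $|\mathcal S_\gamma|$ and $2\kappa$, and (\ref{manyK}) follows.

The representation with $a_i=d$ is obtained in the same way from fine stations, with $\nu_z^\pm$ the point masses at the two atoms. $\square$

\subsection{Proof of part B}\label{partB}

We build a long thin loop through a row of stations and adjust its length one station at a time.

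Let $m\ge2$ and $z_i=(ig,0)$ for $1\le i\le m$. Let $\mathcal D$ be the intersection of the events $S_{z_i}$ with $O(m)$ crossing events, in rectangles of width $s$ and bounded aspect ratio, which do the following. They join consecutive lower walls into one closed path. They join consecutive upper walls. They complete the upper wall to an open circuit around the lower one, which passes at distance about $30s$ below the stations and beyond both ends of the row. All these rectangles stay outside the discs $B(z_i,12s)$. We add the events $S_{z_i}$ by (P3) and then insert the crossings. This gives $\P(\mathcal D)\ge e^{-Cm}$.

On $\mathcal D$, the chosen rungs all lie between the same open cluster and the same closed cluster. So they lie on one loop, which contains the arcs of all the stations. This loop is inside the open circuit, and its diameter is between $(m-1)g$ and $Cms$. Call $L'$ its length.

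We bound $\E(L'\mid\mathcal D)$. Fix a step $e$. Remove from the definition of $\mathcal D$ the event $S_{z_i}$ with $z_i$ within distance $20s$ of $e$, if there is one, and the crossings whose rectangles come within $60s$ of $e$. Call the resulting event $\mathcal D_e$. Restoring this bounded number of events, by (P3) and (\ref{insert}), shows that $\P(\mathcal D)\ge c\,\P(\mathcal D_e)$. Using (P3) once more,
\[
\P(e\text{ has two arms to distance }s,\ \mathcal D)\le C\alpha(s)\P(\mathcal D_e)\le C\alpha(s)\P(\mathcal D).
\]
The circuit lies in a rectangle with $O(ms^2)$ steps. Hence $\E(L'\mid\mathcal D)\le\frac12C_1m\ell(s)$. The events $S_{z_i}$ entered this estimate only through $c_0$, so $C_1$ does not depend on $\lambda$. We now fix
\[
\lambda=\max(\lambda_0,C_1).
\]

Let $\mathcal O$ be generated by the sites outside $\bigcup_iI_{z_i}$. Both $\mathcal D$ and $L''=L'-\sum_iX_{z_i}$ are $\mathcal O$-measurable. By Markov's inequality, the event $\mathcal D'=\mathcal D\cap\{L''\le\lambda m\ell(s)\}$ has probability at least $\frac12e^{-Cm}$.

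Given $k$ and $n$, let $s$ be the largest number of the form $2^is_0$ with $3\lambda k\ell(s)\le n$, and take $m=\lceil n/(3\lambda\ell(s))\rceil$. For $k\ge2$ we have
\[
k\le m\le5k,\qquad2\lambda m\ell(s)\le n\le3\lambda m\ell(s).
\]
On $\mathcal D'$, draw independent values $x_i^\pm$ from $\nu_{z_i}^\pm$ and consider the sums
\[
L''+\sum_{i\le j}x_i^++\sum_{i>j}x_i^-,\qquad0\le j\le m .
\]
The first is at most $n$, the last is at least $n$, and consecutive sums differ by at most $\Lambda\ell(s)$. So one of them is within $\Lambda\ell(s)$ of $n$. For each $j$, the conditional law of $L'$ is at least $\kappa^m$ times the law of the $j$th sum. It follows that
\[
\P\big(|L'-n|\le\Lambda\ell(s)\mid\mathcal O\big)\ge\frac{\kappa^m}{m+1}\qquad\text{on }\mathcal D'.
\]

Call a loop suitable if its length is within $\Lambda\ell(s)$ of $n$ and its diameter is between $(m-1)g$ and $Cms$. If $k_0$ is large, such a loop has at least $n/2$ steps. We have shown that a disc of radius $Cks$ contains a suitable loop with probability at least $e^{-Ck}$. The symmetries of the model act transitively on the steps, and therefore
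\[
\P(\gamma\text{ is suitable})\ge c\,e^{-Ck}\frac n{(ks)^2}\ge e^{-C'k}\alpha(s).
\]
This event is covered by a bounded number of events $A_R$ with $ks\le R\le Cks$. Since $\alpha(s)\ge\alpha(R)$, one of them gives the claim. $\square$

\section{Hulls, ring polymers and lattice gases}\label{appl}

Theorem \ref{main} turns any information on the two-arm probability into a statement about single lengths. In (T) one has $\alpha(R)\asymp R^{-1/4}$, by \cite{DGLZ}. In (FK) with $q=2$ one has $\alpha(R)=R^{-1/3+o(1)}$, by \cite{W}. So $N\asymp n^{4/7}$ in the first case and $N=n^{3/5+o(1)}$ in the second.

\begin{corollary}
\textbf{A.} For critical site percolation on the triangular lattice and all large even $n$,
\[
c\,n^{-8/7}\le\P(L=n)\le C\,n^{-8/7}.
\]
Given $L=n$, the variables $n^{-4/7}\mathrm{rad}(\gamma)$ are tight in $(0,\infty)$.

\smallskip
\textbf{B.} For the critical FK-Ising model on $\Z^2$, $\P(L=n)=n^{-6/5+o(1)}$ as $n\to\infty$ in $4\Z$.
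\end{corollary}

A loop of length $n$ is counted once for each of its steps, so the mean number of such loops per unit area is a constant multiple of $\P(L=n)/n$. The size exponent of hulls is thus $15/7$ for percolation and $11/5$ for the FK-Ising model.

In the model of \cite{CJMS,DS} for a ring polymer at the $\Theta$ point, a self-avoiding polygon of the hexagonal lattice has weight $2^{-h}$, where $h$ is the number of hexagons adjacent to it. The polygon is a loop of (T) with probability $2^{1-h}$. Hence the total weight of the polygons of length $n$, counted up to translation, is of order $n^{-15/7}$, and a ring of length $n$ has size of order $n^{4/7}$.

Finally, place at every vertex of the square lattice a diagonal mirror, the two orientations being equally likely and independent. The orbits of this Lorentz lattice gas are the loops of (FK) with $q=1$, see \cite{ZKC}. By Theorem \ref{main}, for large $n\in4\Z$, a particle whose period is at least $n$ has period exactly $n$ with probability between $c/n$ and $C/n$.

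\end{document}
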